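\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\unn}{\{1,\ldots,n\}}
\newcommand{\unm}{\{1,\ldots,m\}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\Inf}{Inf}
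\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Span}{span}

\begin{document}

\title{How much room is there in Reimer's inequality?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove two lower bounds on the gap in Reimer's inequality, valid for all
events in all finite product spaces. The first states that
\(\mu(A\circ B)/\mu(A)\mu(B)\) is at most the probability that independent
spectral samples of \(A\) and \(B\) are disjoint. The second extends the
influence bounds of Talagrand and Tesio beyond monotone events. We deduce the
case of equality and a dimension-free stability theorem. The method is a short
dimension count which does not use Reimer's theorem. It also gives an inequality
between any two adaptive couplings, for any number of events, which contains
Reimer's inequality and the dual inequality of Kahn, Saks and Smyth.
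\end{abstract}

\section{Introduction}

Let \(\Om_1,\dots,\Om_n\) be finite sets with at least two elements. Each
\(\Om_i\) carries a probability measure \(\mu_i\) which charges every point, and
\((\Om,\mu)\) is the product of these spaces. The main example is the hypercube
\(\{0,1\}^n\) with the Bernoulli measure \(\mu_p\), in which case we write
\(q=1-p\). An event is any subset of \(\Om\). No monotonicity is assumed unless we
say so.

\begin{definition}[Witness, disjoint testimony]
A set \(I\subseteq\unn\) is a witness for an event \(A\) in a configuration \(x\)
if \(A\) contains all the configurations which agree with \(x\) on \(I\). The
disjoint testimony \(A_1\boxtimes\dots\boxtimes A_k\) of \(k\) events is the set of
the \((x^1,\dots,x^k)\) in \(\Om^k\) for which one can find pairwise disjoint sets
\(I_1,\dots,I_k\) such that \(I_j\) is a witness for \(A_j\) in \(x^j\). The
disjoint occurrence \(A_1\circ\dots\circ A_k\) is the set of the \(x\) such that
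\((x,\dots,x)\) belongs to the disjoint testimony.
\end{definition}

\noindent
Van den Berg and Kesten \cite{BK} proved the inequality
\(\mu(A\circ B)\leq\mu(A)\mu(B)\) for increasing events and conjectured it for all
events. The conjecture was settled by Reimer \cite{Reimer}. Our subject is the size
of the gap
\[
\Delta(A,B)\,=\,\mu(A)\mu(B)-\mu(A\circ B)\,.
\]
For increasing events on the hypercube, Cerf and Tesio \cite{CerfTesio} determined
when this gap vanishes. Tesio \cite{Tesio} then bounded it from below, in
particular by an analogue of Talagrand's quantitative FKG inequality
\cite{Talagrand}. Both papers go through the product space gap
\[
D(A,B)\,=\,\mu(A)\mu(B)-\mu\otimes\mu(A\boxtimes B)
\]
and the inequality \(\Delta\geq D\). This route is closed for general events,
because the latter inequality fails (see the discussion in \cite{RT}). For
instance, on the uniform square \(\{0,1\}^2\), the complements of two opposite
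vertices have \(\Delta=1/16\) and \(D=1/8\). We shall bound the two gaps
simultaneously, by allowing a large class of couplings between the configurations.

\begin{definition}[Adaptive coupling]
\label{def:adaptive}
Adaptive couplings of \(k\) copies of \(\mu\) are probability measures on
\(\Om^k\), defined by induction on the number of coordinates. When there is no
coordinate, the only probability measure is an adaptive coupling. Otherwise, an
adaptive coupling is a measure of the form
\begin{equation}
\label{eq:adaptive}
P\,=\,\sum_{s\in\Om_i^k}\kappa(s)\,P_s\otimes\delta_s\,,
\end{equation}
where \(i\) is a coordinate, \(\kappa\) is a probability measure on \(\Om_i^k\)
whose \(k\) marginals are equal to \(\mu_i\), and each \(P_s\) is an adaptive
coupling on the coordinates other than \(i\).
\end{definition}

\noindent
Thus the \(k\) configurations are revealed together, one coordinate at a time. The
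next coordinate, and the way its \(k\) values are coupled, may depend on everything
that has been seen. The diagonal coupling, under which all the configurations are
equal, and the independent coupling \(\mu^{\otimes k}\) are adaptive. Our first
main result compares two unrelated adaptive couplings.

\begin{theorem}
\label{thm:coupling}
Let \(k\geq2\). For all events \(A_1,\dots,A_k\) and all adaptive couplings \(P\)
and \(Q\) of \(k\) copies of \(\mu\),
\[
P(A_1\boxtimes\dots\boxtimes A_k)\,\leq\,Q(A_1\times\dots\times A_k)\,.
\]
\end{theorem}

\noindent
Take \(k=2\). If \(P\) is diagonal and \(Q\) is independent, this is Reimer's
inequality. If \(P\) is independent and \(Q\) is diagonal, this is the dual
inequality of Kahn, Saks and Smyth \cite{KSS}. On the uniform hypercube, we obtain
\(|A\circ B|\leq|A\cap\psi(B)|\) for every map \(\psi\) of the form
\[
\psi(x)_i\,=\,x_i+\psi_i(x_1,\dots,x_{i-1})\pmod 2\,,
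\]
and the choice \(\psi_i=1\) is Reimer's main lemma. From now on, we work with the
smallest gap
\[
\Delta_*(A,B)\,=\,\mu(A)\mu(B)-\sup_P P(A\boxtimes B)\,,
\]
the supremum being over the adaptive couplings. It is at most \(\Delta(A,B)\) and
at most \(D(A,B)\), and it is non-negative by theorem~\ref{thm:coupling}.

\begin{definition}[Spectral weights]
Let \(\E_i\) be the operator which averages over the coordinate \(i\). The
Hoeffding components of a function \(f\) on \(\Om\) are
\[
f_S\,=\,\prod_{i\in S}(1-\E_i)\prod_{i\notin S}\E_i\,f\,,\qquad S\subseteq\unn\,.
\]
They are orthogonal in \(L^2(\mu)\) and their sum is \(f\). The spectral weights of
an event \(A\) are the numbers \(w_A(S)=\|(\1_A)_S\|_2^2\). They add up to
\(\mu(A)\). If \(A\) is not empty, its spectral sample \(\mathcal S_A\) is a random
set with law \(w_A/\mu(A)\).
\end{definition}

\noindent
On the hypercube, \(w_A(S)\) is the square of the Fourier coefficient of \(\1_A\)
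at \(S\), see \cite[chapter~8]{ODonnell}. Our second main result is a spectral form
of Reimer's inequality.

\begin{theorem}
\label{thm:spectral}
For all events \(A\) and \(B\),
\[
\Delta_*(A,B)\,\geq\,\Gamma(A,B)\,\coloneqq\,
\sum_{S\cap T\neq\varnothing}w_A(S)\,w_B(T)\,.
\]
In particular, if the events are not empty and their spectral samples are drawn
independently,
\[
\mu(A\circ B)\,\leq\,\mu(A)\,\mu(B)\,
\P(\mathcal S_A\cap\mathcal S_B=\varnothing)\,.
\]
\end{theorem}

\noindent
The constant \(1\) in front of \(\Gamma\) is optimal. The theorem settles the case
of equality, which was obtained in \cite{CerfTesio} for increasing events.

\begin{corollary}
\label{cor:equality}
Two events satisfy \(\mu(A\circ B)=\mu(A)\mu(B)\) if and only if they depend on
disjoint sets of coordinates.
\end{corollary}

We turn to influences. On the hypercube, \(\Inf_i(A)\) denotes the probability that
the coordinate \(i\) is pivotal for \(A\). Without monotonicity, the sum
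\(\sum_i\Inf_i(A)\Inf_i(B)\) can be large while the gap is tiny, so another notion
is needed.

\begin{definition}[Martingale influence]
Let \(\F_i\) be the sigma-field generated by the first \(i\) coordinates. For an
event \(A\), we set
\[
\xi_i^A\,=\,\E[\1_A\mid\F_i]-\E[\1_A\mid\F_{i-1}]\,,
\qquad
J_i(A)\,=\,\frac12\,\E|\xi_i^A|\,.
\]
\end{definition}

\noindent
Let \(\theta\leq1/4\) be the maximum of \(\mu_i(C)(1-\mu_i(C))\) over all the
coordinates \(i\) and all the subsets \(C\) of \(\Om_i\). Define
\[
\J(A,B)\,=\,\sum_{i=1}^nJ_i(A)J_i(B)\,,
\qquad
R(A,B)\,=\,\theta\sqrt{\Var(\1_A)\Var(\1_B)}\,.
\]

\begin{theorem}
\label{thm:influence}
For all events \(A\) and \(B\), and for every ordering of the coordinates, we have
\(\J(A,B)\leq R(A,B)\) and
\[
\Delta_*(A,B)\,\geq\,\frac{\J(A,B)}{4\log\bigl(e\,R(A,B)/\J(A,B)\bigr)}\,,
\]
where the fraction is read as zero if \(\J(A,B)=0\).
\end{theorem}

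\noindent
Under \(\mu_p\), we have \(\theta=pq\), and \(J_i(A)=pq\Inf_i(A)\) whenever \(A\) is
monotone. Hence theorem~\ref{thm:influence} contains the influence bound of
\cite{Tesio}. It contains Talagrand's inequality as well, since
\(\Delta(A,B^c)=\mu_p(A\cap B)-\mu_p(A)\mu_p(B)\) for increasing \(A\) and \(B\).

Our last result is a stable version of corollary~\ref{cor:equality}. Let \(x\) have
law \(\mu\), and let \(x^\eps\) be obtained from \(x\) by resampling each coordinate
independently with probability \(\eps\). We set
\(\NS_\eps(A)=\P(\1_A(x)\neq\1_A(x^\eps))\). Denoting by \(p_i\) the smallest atom of
\(\mu_i\), we also set
\[
\lambda\,=\,\min_{1\leq i\leq n}\frac{1-2p_i}{\log(1/p_i-1)}\,,
\]
the fraction being equal to \(1/2\) when \(p_i=1/2\). This is the log-Sobolev
constant of \(\mu\), and it belongs to \(]0,1/2]\).

\begin{theorem}
\label{thm:stability}
For all events \(A\) and \(B\) and every \(\eps\) in \(]0,1[\), there exist two
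events \(A'\) and \(B'\), depending on disjoint sets of coordinates, such that
\[
\mu(A\triangle A')+\mu(B\triangle B')
\,\leq\,
\NS_\eps(A)+\NS_\eps(B)+\frac{16}{\eps}\,\Delta_*(A,B)^{\lambda\eps/4}\,.
\]
\end{theorem}

\noindent
So, for a fixed bias, two noise stable events in the sense of \cite{BKS} which almost
realize equality are close to two events which realize it exactly, whatever the
dimension. We show in section~\ref{sec:examples} that this is false without noise
stability. We also show there that neither of theorems~\ref{thm:spectral}
and~\ref{thm:influence} implies the other.

Reimer's inequality has been extended to functions by Goldstein and Rinott
\cite{GR}, and his main lemma was used by van den Berg and Jonasson \cite{BJ} to
treat some non-product measures. Radhakrishnan and Tassion \cite{RT} gave an
interpolation formula for the loss in this lemma, and Gladkov \cite{Gladkov} proved
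versions of the Harris and BK inequalities in which two configurations are coupled
by a decision tree. These last two works concern increasing events. We know of no
earlier description of equality or near equality for general events. For two events
on the hypercube, and couplings which are products over the coordinates,
theorem~\ref{thm:coupling} follows from Reimer's lemma applied in subcubes. The
proof of theorem~\ref{thm:influence} uses couplings which are not of this kind.

The closest predecessor of theorem~\ref{thm:spectral} is in the proof of Chv\'atal's
conjecture by Chang, Liu and Liu. Together with Reimer's lemma, their inequality
\cite[theorem~1.4]{CLL} gives
\begin{equation}
\label{eq:odd}
\Delta(A,B)\,\geq\,2\sum_{|S\cap T|\text{ odd}}w_A(S)\,w_B(T)
\end{equation}
for increasing events on the uniform hypercube. They use monotonicity to construct
many functions with prescribed support and Fourier support, and they bound the number
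of such functions by a sum of squares. Our trace estimate plays the role of their
second step, and we recover \eqref{eq:odd} for all events.

Several other ideas are borrowed. Attaching a tensor product vector to each
configuration is the basis of Reimer's proof; a different linear-algebraic approach
to his lemma is presented in \cite{BDST}. Relative dimensions in place of
probabilities, and the extremality of subspaces in general position, are familiar in
quantum satisfiability \cite{AKS,LMSS}. Reverse hypercontractivity goes back to
Borell \cite{Borell}, see also \cite{MOS}, and it was applied to correlation
inequalities by Keller, Mossel and Sen \cite{KMS}.

Section~\ref{sec:sketch} explains the method on the uniform hypercube, and contains a
complete proof of Reimer's inequality in that case. The general dimension count is
carried out in section~\ref{sec:generic}, and two analytic estimates are proved in
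section~\ref{sec:analytic}. The theorems are deduced in section~\ref{sec:proofs} and
tested on examples in section~\ref{sec:examples}.

\section{Proof strategy}
\label{sec:sketch}

In this section, \(\mu\) is the uniform measure on \(\{0,1\}^n\). Let \(e_0,e_1\) be
the canonical basis of \(\C^2\). To an event \(A\), we associate the subspace
\(V(A)\) of \((\C^2)^{\otimes n}\) spanned by the vectors
\(e_{x_1}\otimes\dots\otimes e_{x_n}\), for \(x\) in \(A\). Let \(g_1,\dots,g_n\) be
invertible \(2\times2\) matrices and let \(g=g_1\otimes\dots\otimes g_n\). We claim
that
\begin{equation}
\label{eq:model}
|A\circ B|\,\leq\,\dim\bigl(V(A)\cap gV(B)\bigr)\,.
\end{equation}
For each \(x\) in \(A\circ B\), choose a witness \(I\) for \(A\) whose complement is
a witness for \(B\). Let \(v_x(g)\) be the tensor product whose \(i\)-th factor is
\(e_{x_i}\) if \(i\in I\), and \(g_ie_{x_i}\) otherwise. The factors in \(I\) force
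\(v_x(g)\) to lie in \(V(A)\), and the other factors force it to lie in \(gV(B)\).
When \(g\) is the identity, the vectors \(v_x(g)\) are distinct basis vectors. Since
linear independence is the non-vanishing of a polynomial, they remain independent
for a dense set of matrices \(g_1,\dots,g_n\). The dimension of the intersection can
only increase in the limit, so \eqref{eq:model} holds for every \(g\).

If each \(g_i\) exchanges \(e_0\) and \(e_1\), then \eqref{eq:model} is Reimer's main
lemma. Suppose instead that each \(g_i\) is the unitary Hadamard matrix, and let
\(M\) and \(N\) be the orthogonal projections on \(V(A)\) and \(gV(B)\). The operator
\(MNM\) has its spectrum in \([0,1]\) and it fixes the intersection, whence
\[
|A\circ B|\,\leq\,\tr\bigl((MNM)^2\bigr)\,\leq\,\tr(MNM)\,=\,2^{-n}|A|\,|B|\,.
\]
The last equality holds because all the entries of \(g\) have modulus \(2^{-n/2}\),
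as in the uncertainty principle of Donoho and Stark \cite{DS}. The two ends of this
chain form Reimer's inequality. The second term can be computed exactly, and it gives
\eqref{eq:odd}. To replace odd intersections by non-empty ones, and to treat general
measures, we let each coordinate live in \(\C^m\), we use random unitary matrices,
and we send \(m\) to infinity.

For theorem~\ref{thm:coupling}, we consider the minimum over \(g\) of the right-hand
side of \eqref{eq:model}. It is attained outside an algebraic hypersurface. Therefore
one choice of the matrices is optimal for all the sections of the events at the same
time. This is what allows an induction on the dimension in which different sections
are coupled in different ways.

For theorem~\ref{thm:influence}, we choose a coupling \(Q\) which pushes the
martingale increments \(\xi_i^A\) and \(\xi_i^B\) in opposite directions. If its
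strength is of order \(\eps\), we hope for a covariance of order \(-\eps\J\). However,
the coupling also changes the joint law of the sizes of the increments. Reverse
hypercontractivity shows that this costs at most a factor \((\J/R)^{O(\eps)}\), and
the logarithm in the theorem comes from the best choice of \(\eps\).
Theorem~\ref{thm:stability} is obtained by applying the result in a random order.

\section{Generic intersections}
\label{sec:generic}

In this section, we fix two integers \(k,m\geq2\), and we assume that all the numbers
\(\mu_i(t)\) are multiples of \(1/m\). An adaptive coupling is called \(m\)-rational
if it can be built, as in definition~\ref{def:adaptive}, from measures \(\kappa\)
whose values are all multiples of \(1/m\).

Let \(e_1,\dots,e_m\) be the canonical basis of \(\C^m\). For each coordinate \(i\),
fix a map \(\phi_i\) from \(\unm\) to \(\Om_i\) which sends the uniform measure to
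\(\mu_i\). For \(t\) in \(\Om_i\) and for an event \(A\), we set
\[
V_i(t)\,=\,\Span\{\,e_a:\phi_i(a)=t\,\}\,,
\qquad
V(A)\,=\,\bigoplus_{x\in A}V_1(x_1)\otimes\dots\otimes V_n(x_n)\,.
\]
The group \(G_n=GL_m(\C)^n\) acts on \((\C^m)^{\otimes n}\) factor by factor. An
element of \(G_n^k\) is written \(g=(g^1,\dots,g^k)\), with
\(g^j=(g^j_1,\dots,g^j_n)\). The central quantity of the paper is
\[
d(A_1,\dots,A_k)\,=\,m^{-n}\min_{g\in G_n^k}\ \dim\bigcap_{j=1}^kg^jV(A_j)\,.
\]
We allow \(n=0\). In that case \(\Om\) is a single point, \(V(\Om)=\C\) and
\(V(\varnothing)=\{0\}\).

We say that a property of \(g\in G_n^k\) holds generically if it holds outside the
zero set of some non-zero polynomial in the entries of the matrices \(g_i^j\). A
product of non-zero polynomials is non-zero, hence finitely many generic properties
are always satisfied by a common \(g\) in \(G_n^k\). We shall use the following
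consequence of the description of the rank by minors:
\begin{equation}
\label{eq:rank}
\parbox{0.82\textwidth}{if a matrix with entries polynomial in \(g\) has rank at
least \(r\) for one value of \(g\), then it has rank at least \(r\) generically.}
\end{equation}

\begin{lemma}
\label{lem:generic}
The minimum defining \(d(A_1,\dots,A_k)\) is attained generically.
\end{lemma}

\begin{proof}
The intersection is isomorphic to the kernel of the linear map
\[
(v_1,\dots,v_k)\in V(A_1)\times\dots\times V(A_k)
\,\longmapsto\,
(g^1v_1-g^jv_j)_{2\leq j\leq k}\,.
\]
The matrix of this map is polynomial in \(g\), so its rank is generically maximal by
\eqref{eq:rank}.
\end{proof}

\noindent
The next lemma realizes a coupling of one coordinate by permutation matrices.

\begin{lemma}
\label{lem:align}
Let \(\kappa\) be a probability measure on \(\Om_i^k\), with all its marginals equal
to \(\mu_i\), whose values are multiples of \(1/m\). Let \(s(1),\dots,s(m)\) be a
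list in which each \(s=(s^1,\dots,s^k)\) of \(\Om_i^k\) appears \(m\kappa(s)\) times.
There exist permutation matrices \(\sigma^1,\dots,\sigma^k\) such that, for every
\(j\) and every \(t\) in \(\Om_i\),
\[
\sigma^jV_i(t)\,=\,\Span\{\,e_a:s^j(a)=t\,\}\,.
\]
\end{lemma}

\begin{proof}
The maps \(a\mapsto\phi_i(a)\) and \(a\mapsto s^j(a)\) both take each value \(t\)
exactly \(m\mu_i(t)\) times. They therefore differ by a permutation of \(\unm\).
\end{proof}

\noindent
We now place \(d\) between the two sides of theorem~\ref{thm:coupling}, starting with
the upper bound.

\begin{proposition}
\label{prop:upper}
For every \(m\)-rational adaptive coupling \(Q\),
\[
d(A_1,\dots,A_k)\,\leq\,Q(A_1\times\dots\times A_k)\,.
\]
\end{proposition}

\begin{proof}
We use induction on \(n\). For \(n=0\), both sides are \(1\) if none of the events is
empty, and \(0\) otherwise. Let \(n\geq1\). After relabeling the coordinates, we can
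write \(Q=\sum_s\kappa(s)\,Q_s\otimes\delta_s\) with \(\kappa\) a measure on
\(\Om_n^k\). Let \(s(a)\) and \(\sigma^j\) be given by lemma~\ref{lem:align}. For
\(t\) in \(\Om_n\), we denote by \(A_{j,t}\) the section \(\{x':(x',t)\in A_j\}\).

Let \(h\) belong to \(G_{n-1}^k\) and set \(g^j=(h^j,\sigma^j)\). Then
\[
g^jV(A_j)
\,=\,\bigoplus_{t\in\Om_n}h^jV(A_{j,t})\otimes\sigma^jV_n(t)
\,=\,\bigoplus_{a=1}^mh^jV(A_{j,s^j(a)})\otimes e_a\,.
\]
A vector \(\sum_av_a\otimes e_a\) thus belongs to \(g^jV(A_j)\) if and only if each
\(v_a\) belongs to \(h^jV(A_{j,s^j(a)})\). It follows that
\[
\dim\bigcap_{j=1}^kg^jV(A_j)
\,=\,\sum_{s\in\Om_n^k}m\,\kappa(s)\,\dim\bigcap_{j=1}^kh^jV(A_{j,s^j})\,.
\]
By lemma~\ref{lem:generic}, we can choose \(h\) so as to minimize all the dimensions
on the right-hand side simultaneously. Dividing by \(m^n\) and using the induction
hypothesis, we get
\[
d(A_1,\dots,A_k)
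\,\leq\,\sum_s\kappa(s)\,d(A_{1,s^1},\dots,A_{k,s^k})
\,\leq\,\sum_s\kappa(s)\,Q_s(A_{1,s^1}\times\dots\times A_{k,s^k})\,,
\]
and the last sum is \(Q(A_1\times\dots\times A_k)\).
\end{proof}

\noindent
For the lower bound, we need the analogue of the vectors \(v_x(g)\). Given
\(\bx=(x^1,\dots,x^k)\) in \(\Om^k\) and a map \(c:\unn\to\{1,\dots,k\}\), we define
the subspace
\[
W(\bx,c,g)\,=\,\bigotimes_{i=1}^n\,g_i^{c(i)}\,V_i\bigl(x_i^{c(i)}\bigr)\,.
\]

\begin{lemma}
\label{lem:span}
Let \(P\) be an \(m\)-rational adaptive coupling and let \(E\) be a subset of
\(\Om^k\). For each \(\bx\) in \(E\), let \(c_{\bx}\) be any map from \(\unn\) to
\(\{1,\dots,k\}\). Then, generically,
\begin{equation}
\label{eq:span}
\dim\sum_{\bx\in E}W(\bx,c_{\bx},g)\,\geq\,m^nP(E)\,.
\end{equation}
\end{lemma}

\begin{proof}
The sum is spanned by finitely many vectors which are polynomial in \(g\). By
\eqref{eq:rank}, it is enough to find one \(g\) for which \eqref{eq:span} holds. We
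use again induction on \(n\), the case \(n=0\) being clear. Let \(n\geq1\), relabel
the coordinates so that \(P=\sum_s\kappa(s)\,P_s\otimes\delta_s\) with \(\kappa\) a
measure on \(\Om_n^k\), and take \(s(a)\) and \(\sigma^j\) from
lemma~\ref{lem:align}. For \(s\) in \(\Om_n^k\) and \(h\) in \(G_{n-1}^k\), we set
\[
E_s\,=\,\{\,\bx':(\bx',s)\in E\,\}\,,
\qquad
Z_s(h)\,=\,\sum_{\bx'\in E_s}W\bigl(\bx',c'_{(\bx',s)},h\bigr)\,,
\]
where \(c'\) is the restriction of \(c\) to the first \(n-1\) coordinates. By the
induction hypothesis, there is an \(h\) such that
\(\dim Z_s(h)\geq m^{n-1}P_s(E_s)\) for all \(s\). Let \(g^j=(h^j,\sigma^j)\).

Fix \(a\) in \(\unm\). The vector \(e_a\) belongs to \(\sigma^jV_n(s^j(a))\) for
every \(j\). Consequently, if \(\bx=(\bx',s(a))\) is in \(E\), then, whatever the
value of \(c_{\bx}(n)\), the space \(W(\bx,c_{\bx},g)\) contains
\(W(\bx',c'_{\bx},h)\otimes e_a\). The sum in \eqref{eq:span} therefore contains the
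direct sum of the spaces \(Z_{s(a)}(h)\otimes e_a\), \(1\leq a\leq m\), and its
dimension is at least
\[
\sum_sm\,\kappa(s)\,m^{n-1}P_s(E_s)\,=\,m^nP(E)\,.\qedhere
\]
\end{proof}

\begin{proposition}
\label{prop:lower}
For every \(m\)-rational adaptive coupling \(P\),
\[
P(A_1\boxtimes\dots\boxtimes A_k)\,\leq\,d(A_1,\dots,A_k)\,.
\]
\end{proposition}

\begin{proof}
Let \(E=A_1\boxtimes\dots\boxtimes A_k\). A set containing a witness is a witness. So
for each \(\bx\) in \(E\) there is a map \(c_{\bx}\) such that, for every \(j\), the
set \(I_j=c_{\bx}^{-1}(j)\) is a witness for \(A_j\) in \(x^j\). This means that
\(V(A_j)\) contains the tensor product whose \(i\)-th factor is \(V_i(x_i^j)\) for
\(i\) in \(I_j\), and the whole of \(\C^m\) for the other \(i\). Hence \(g^jV(A_j)\)
contains the tensor product with factors \(g_i^jV_i(x_i^j)\) on \(I_j\) and \(\C^m\)
elsewhere, and in particular it contains \(W(\bx,c_{\bx},g)\). We have proved that,
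for every \(g\),
\[
\sum_{\bx\in E}W(\bx,c_{\bx},g)\,\subseteq\,\bigcap_{j=1}^kg^jV(A_j)\,.
\]
It remains to compare the dimensions for a \(g\) at which the conclusions of
lemmas~\ref{lem:generic} and~\ref{lem:span} both hold.
\end{proof}

\section{Analytic estimates}
\label{sec:analytic}

We prove here one estimate for theorem~\ref{thm:spectral} and one for
theorem~\ref{thm:influence}.

\subsection{A trace estimate}

We keep the assumptions and the notation of section~\ref{sec:generic}, with \(k=2\).
The computation below is an elementary instance of the asymptotic freeness of
randomly rotated matrices, a phenomenon discovered by Voiculescu \cite{Voiculescu}.

\begin{proposition}
\label{prop:trace}
For all events \(A\) and \(B\),
\[
d(A,B)\,\leq\,\sum_{S,T\subseteq\unn}
\Bigl(\frac{-1}{m-1}\Bigr)^{|S\cap T|}w_A(S)\,w_B(T)\,.
\]
\end{proposition}

\begin{proof}
We begin with one coordinate. Let \(\zeta\) be a primitive \(m\)-th root of unity, let
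\(\pi\) be a uniform random permutation of \(\unm\), and let \(u\) be the unitary
matrix with entries \(u_{ab}=\zeta^{a\pi(b)}/\sqrt m\). We need the moments
\[
\Lambda(a,a',b,b')\,=\,
\E\bigl[u_{ab}\,\overline{u_{a'b}}\,u_{a'b'}\,\overline{u_{ab'}}\bigr]\,.
\]
If \(a=a'\) or \(b=b'\), the product is equal to \(m^{-2}\). Suppose that
\(a\neq a'\). The rows \(a\) and \(a'\) are orthogonal, so the sum of \(\Lambda\) over
all the pairs \((b,b')\) is zero. The pairs with \(b=b'\) contribute \(1/m\), and the
\(m(m-1)\) others contribute equally, because \(\pi\) is uniform. Thus, in all cases,
\[
\Lambda(a,a',b,b')\,=\,
\frac1{m^2}\Bigl(1-\frac m{m-1}\,\1_{a\neq a'}\1_{b\neq b'}\Bigr)\,.
\]
Let \(\Pi_0\) be the \(m\times m\) matrix with all entries \(1/m\), and let
\(\Pi_1=\mathrm{Id}-\Pi_0\). Substituting \(1=m^2\,\Pi_0(a,a')\Pi_0(b,b')\) and
\(\1_{a\neq a'}=(m-1)\Pi_0(a,a')-\Pi_1(a,a')\), and expanding, we find
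\begin{equation}
\label{eq:moment}
\Lambda(a,a',b,b')\,=\,\frac1m\sum_{\alpha,\beta\in\{0,1\}}
\Bigl(\frac{-1}{m-1}\Bigr)^{\alpha\beta}\,\Pi_\alpha(a,a')\,\Pi_\beta(b,b')\,.
\end{equation}

Now let \(U\) be the tensor product of \(n\) independent copies of \(u\). From here
on, the indices \(a,a',b,b'\) range over \(\unm^n\). Let
\(\phi(a)=(\phi_i(a_i))_{i\leq n}\), and set \(f=\1_A\circ\phi\) and
\(h=\1_B\circ\phi\). The orthogonal projections on \(V(A)\) and on \(UV(B)\) are
\(M=\operatorname{diag}(f)\) and \(N=U\operatorname{diag}(h)\,U^*\). The operator
\((MNM)^2\) is positive semidefinite and fixes \(V(A)\cap UV(B)\) pointwise. Hence,
for every realization of \(U\),
\[
m^nd(A,B)\,\leq\,\tr(MNMN)
\,=\,\sum_{a,a',b,b'}f(a)f(a')h(b)h(b')\,
U_{ab}\,\overline{U_{a'b}}\,U_{a'b'}\,\overline{U_{ab'}}\,.
\]
We take expectations and apply \eqref{eq:moment} in each coordinate. Let \(\Pi_S\) be
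the tensor product whose factors are \(\Pi_1\) on \(S\) and \(\Pi_0\) outside \(S\).
For the standard inner product, we obtain
\[
m^nd(A,B)\,\leq\,m^{-n}\sum_{S,T}\Bigl(\frac{-1}{m-1}\Bigr)^{|S\cap T|}
\langle f,\Pi_Sf\rangle\,\langle h,\Pi_Th\rangle\,.
\]
Since \(\phi_i\) sends the uniform measure to \(\mu_i\), we have
\(\Pi_Sf=(\1_A)_S\circ\phi\). Therefore \(\langle f,\Pi_Sf\rangle=m^nw_A(S)\), and
likewise \(\langle h,\Pi_Th\rangle=m^nw_B(T)\). The result follows.
\end{proof}

\subsection{Reverse hypercontractivity for adaptive couplings}

The measure \(\mu\) is arbitrary again. For a non-negative function \(u\) and \(r>0\),
we write \(\|u\|_r=\E[u^r]^{1/r}\). For a subset \(C\) of \(\Om_i\), we set
\(\chi_C=\1_C-\mu_i(C)\). The following lemma is a form of Pinsker's inequality for
R\'enyi divergences \cite{Gilardoni}, and we include its short proof.

\begin{lemma}
\label{lem:pinsker}
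Let \(u\geq0\) be a function on \((\Om_i,\mu_i)\) with \(\E[u]=1\), let
\(C\subseteq\Om_i\) and let \(0<\eps<1\). Then
\(\|u\|_{1-\eps}\leq\exp\bigl(-2\eps\,\E[u\chi_C]^2\bigr)\).
\end{lemma}

\begin{proof}
Set \(r=1-\eps\) and \(\delta=\E[u\chi_C]\). For every real \(t\), H\"older's
inequality gives
\[
\E[u^r]\,\leq\,\E\bigl[ue^{-t\chi_C}\bigr]^r\;
\E\bigl[e^{tr\chi_C/\eps}\bigr]^{\eps}\,.
\]
The function \(\chi_C\) takes its values in an interval of length one. Its mean is
\(\delta\) under \(u\mu_i\) and \(0\) under \(\mu_i\). Applying Hoeffding's lemma to
these two probability measures, we get
\[
\log\|u\|_r\,\leq\,-t\delta+\frac{t^2}8+\frac{t^2r}{8\eps}
\,=\,-t\delta+\frac{t^2}{8\eps}\,,
\]
and we choose \(t=4\eps\delta\).
\end{proof}

\noindent
Let \(0<\eps<1\) and \(\eta=1-e^{-4\eps}\). For any two subsets \(C,C'\) of \(\Om_i\),
the formula
\begin{equation}
\label{eq:kappa}
\kappa(s,t)\,=\,\mu_i(s)\mu_i(t)\bigl(1-\eta\,\chi_C(s)\chi_{C'}(t)\bigr)
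\end{equation}
defines a probability measure on \(\Om_i^2\) with both marginals equal to \(\mu_i\),
because \(\chi_C\) and \(\chi_{C'}\) are centered and bounded by one in absolute
value.

\begin{proposition}
\label{prop:reverse}
Let \(Q\) be an adaptive coupling in which every step is of the form
\eqref{eq:kappa}, the sets \(C\) and \(C'\) being allowed to depend on the past. For
all non-negative functions \(u\) and \(v\) on \(\Om\),
\[
\int u(x)v(y)\,dQ(x,y)\,\geq\,\|u\|_{1-\eps}\,\|v\|_{1-\eps}\,.
\]
\end{proposition}

\begin{proof}
Suppose first that \(n=1\). We may assume that \(\E[u]=\E[v]=1\). The numbers
\(\delta=\E[u\chi_C]\) and \(\delta'=\E[v\chi_{C'}]\) then belong to \([-1,1]\). By
convexity, \(e^{-4\eps z}\leq1-\eta z\) for \(z\) in \([0,1]\). Together with
lemma~\ref{lem:pinsker}, this yields
\[
\int u(s)v(t)\,d\kappa(s,t)\,=\,1-\eta\delta\delta'
\,\geq\,e^{-4\eps|\delta\delta'|}
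\,\geq\,e^{-2\eps\delta^2}e^{-2\eps\delta'^2}
\,\geq\,\|u\|_{1-\eps}\|v\|_{1-\eps}\,.
\]
For \(n\geq2\), we condition on the values \((s,t)\) of the coordinate which is
revealed first, and we denote by \(u_s\) and \(v_t\) the corresponding sections. By
induction, the integral is at least
\(\sum_{s,t}\kappa(s,t)\|u_s\|_{1-\eps}\|v_t\|_{1-\eps}\). We conclude by applying the
case \(n=1\) to the functions \(s\mapsto\|u_s\|_{1-\eps}\) and
\(t\mapsto\|v_t\|_{1-\eps}\).
\end{proof}

\section{Proof of the main results}
\label{sec:proofs}

\subsection{The coupling inequality and the spectral lower bound}

We first reduce both statements to rational data. Fix recursive descriptions
\eqref{eq:adaptive} of the couplings involved. Keep fixed the coordinate chosen at
each step, and regard the values of all the measures \(\mu_i\) and \(\kappa\) as
parameters. These parameters are only required to be non-negative and to satisfy
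finitely many linear equations with integer coefficients. They thus range over a
polytope with rational vertices, in which the rational points are dense. The sets
\(A_1\boxtimes\dots\boxtimes A_k\) and \(A_1\times\dots\times A_k\) do not depend on
the parameters, while their probabilities and the spectral weights are polynomials in
them. So we may assume that all the parameters are rational. The results of
section~\ref{sec:generic} and proposition~\ref{prop:trace} then apply for every
\(m\geq2\) which is a multiple of their common denominator.

\begin{proof}[Proof of theorem~\ref{thm:coupling}]
Combine propositions~\ref{prop:lower} and~\ref{prop:upper} for one such \(m\).
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:spectral}]
Let \(P\) be an adaptive coupling. Propositions~\ref{prop:lower}
and~\ref{prop:trace} give
\begin{equation}
\label{eq:finite-m}
P(A\boxtimes B)\,\leq\,
\sum_{S,T}\Bigl(\frac{-1}{m-1}\Bigr)^{|S\cap T|}w_A(S)\,w_B(T)
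\end{equation}
for arbitrarily large values of \(m\). As \(m\) goes to infinity, the right-hand side
converges to
\[
\sum_{S\cap T=\varnothing}w_A(S)\,w_B(T)\,=\,\mu(A)\mu(B)-\Gamma(A,B)\,.
\]
Taking the supremum over \(P\) finishes the proof.
\end{proof}

\noindent
On the uniform hypercube, the diagonal coupling is \(2\)-rational, and
\eqref{eq:finite-m} with \(m=2\) is the inequality \eqref{eq:odd} for arbitrary
events.

\begin{proof}[Proof of corollary~\ref{cor:equality}]
If the events depend on disjoint sets of coordinates, they are independent and
\(A\circ B=A\cap B\). Conversely, suppose that \(\Delta(A,B)=0\), so that
\(\Gamma(A,B)=0\). Let \(K\) be the union of the sets \(S\) with \(w_A(S)>0\). Every
\(T\) with \(w_B(T)>0\) is disjoint from \(K\). A Hoeffding component \(f_S\) depends
only on the coordinates in \(S\), and it vanishes identically if its norm is zero.
Hence \(\1_A\) depends only on the coordinates in \(K\), and \(\1_B\) only on the
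others.
\end{proof}

\subsection{The influence lower bound}

\begin{proof}[Proof of theorem~\ref{thm:influence}]
We write \(\J=\J(A,B)\) and \(R=R(A,B)\). For a configuration \(x\), we define
\[
C_i^A(x)\,=\,\{\,s\in\Om_i:\xi_i^A(x_1,\dots,x_{i-1},s)>0\,\}\,,
\qquad
u_i\,=\,\E\bigl[(\xi_i^A)_+\mid\F_{i-1}\bigr]\,,
\]
and we define \(C_i^B\) and \(v_i\) in the same way from \(B\). Since \(\xi_i^A\) is
centered conditionally on \(\F_{i-1}\), we have \(\|u_i\|_1=J_i(A)\) and
\begin{equation}
\label{eq:ui}
u_i(x)\,=\,\sum_{s\in\Om_i}\mu_i(s)\,
\xi_i^A(x_1,\dots,x_{i-1},s)\,\chi_{C_i^A(x)}(s)\,.
\end{equation}
The Cauchy-Schwarz inequality applied to \eqref{eq:ui} gives
\(u_i^2\leq\theta\,\E[(\xi_i^A)^2\mid\F_{i-1}]\). Hence
\(\sum_i\|u_i\|_2^2\leq\theta\Var(\1_A)\), and similarly for \(B\). It follows that
\begin{equation}
\label{eq:JR}
\J\,=\,\sum_{i=1}^n\|u_i\|_1\|v_i\|_1
\,\leq\,\sum_{i=1}^n\|u_i\|_2\|v_i\|_2\,\leq\,R\,.
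\end{equation}
We know already that \(\Delta_*(A,B)\geq0\), so we may assume that \(\J>0\).

Let \(0<\eps<1\) and \(\eta=1-e^{-4\eps}\). Let \(Q\) be the adaptive coupling which
reveals a pair \((x,y)\) in the order \(1,\dots,n\), and which uses at step \(i\) the
measure \eqref{eq:kappa} with \(C=C_i^A(x)\) and \(C'=C_i^B(y)\). These two sets
depend only on the previous steps. Under \(Q\), the sequences \(\xi_i^A(x)\) and
\(\xi_i^B(y)\) are martingale increments for the filtration of the pair. By
\eqref{eq:kappa} and \eqref{eq:ui}, the conditional expectation of their product
given the first \(i-1\) steps is \(-\eta\,u_i(x)v_i(y)\). Therefore
\[
Q(A\times B)-\mu(A)\mu(B)
\,=\,\sum_{i=1}^n\int\xi_i^A(x)\,\xi_i^B(y)\,dQ
\,=\,-\eta\sum_{i=1}^n\int u_i(x)v_i(y)\,dQ\,.
\]
Theorem~\ref{thm:coupling} and proposition~\ref{prop:reverse} now give
\begin{equation}
\label{eq:gap-sigma}
\Delta_*(A,B)\,\geq\,\eta\,\Sigma\,,
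\qquad\text{where}\quad
\Sigma\,=\,\sum_{i=1}^n\|u_i\|_{1-\eps}\|v_i\|_{1-\eps}\,.
\end{equation}

It remains to compare \(\Sigma\) with \(\J\). The number
\(\gamma=(1-\eps)/(1+\eps)\) satisfies \(\gamma/(1-\eps)+(1-\gamma)/2=1\), so that
\(\|u\|_1\leq\|u\|_{1-\eps}^\gamma\|u\|_2^{1-\gamma}\) for every \(u\geq0\). We apply
this to \(u_i\) and \(v_i\), and we sum over \(i\) with the help of H\"older's
inequality and \eqref{eq:JR}. We get \(\J\leq\Sigma^\gamma R^{1-\gamma}\), that is,
\[
\Sigma\,\geq\,\J\,(\J/R)^{2\eps/(1-\eps)}\,.
\]
Let \(L=\log(eR/\J)\), which is at least one, and choose \(\eps=1/(2L)\). Then
\[
(\J/R)^{2\eps/(1-\eps)}\,=\,\exp\Bigl(-\frac{2L-2}{2L-1}\Bigr)\,\geq\,\frac1e\,,
\qquad
\eta\,=\,1-e^{-2/L}\,\geq\,\frac{1-e^{-2}}L\,.
\]
Since \((1-e^{-2})/e>1/4\), inequality \eqref{eq:gap-sigma} yields
\(\Delta_*(A,B)\geq\J/(4L)\).
\end{proof}

\subsection{Stability}

For \(0<\rho<1\), let \(T_\rho f=\sum_S\rho^{|S|}f_S\) be the noise operator. We shall
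use the hypercontractive inequality
\begin{equation}
\label{eq:hyper}
\|T_\rho f\|_2\,\leq\,\|f\|_{1+\rho^{4\lambda}}\,,
\end{equation}
which holds for every real function \(f\) on \(\Om\). It is the dual form of
\cite[theorem~3.5]{DSC}, the log-Sobolev constant being given by
\cite[theorem~A.1 and lemma~3.2]{DSC}.

\begin{proof}[Proof of theorem~\ref{thm:stability}]
We write \(\Delta_*=\Delta_*(A,B)\), which belongs to \([0,1]\), and we set
\[
\alpha_i\,=\,\sum_{S\ni i}(1-\eps)^{|S|}w_A(S)\,,
\qquad
\beta_i\,=\,\sum_{T\ni i}(1-\eps)^{|T|}w_B(T)\,.
\]
The main step is the estimate
\begin{equation}
\label{eq:affinity}
\sum_{i=1}^n\sqrt{\alpha_i\beta_i}\,\leq\,\frac8\eps\,\Delta_*^{\lambda\eps/4}\,.
\end{equation}

Fix an ordering of the coordinates. Since \(\log(ez)\leq z\) and \(R\leq1/16\),
theorem~\ref{thm:influence} implies that \(\Delta_*\geq4\J^2\). Thus
\[
\sum_{i=1}^n\|\xi_i^A\|_1\|\xi_i^B\|_1\,=\,4\J\,\leq\,2\sqrt{\Delta_*}\,,
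\qquad\text{while}\qquad
\sum_{i=1}^n\|\xi_i^A\|_2\|\xi_i^B\|_2\,\leq\,1\,.
\]
Let \(\rho=(1-\eps)^{1/4}\) and
\(\gamma=(1-\rho^{4\lambda})/(1+\rho^{4\lambda})\). By concavity,
\(\rho\leq1-\eps/4\) and \(\rho^{4\lambda}\leq1-\lambda\eps\), so that
\(\gamma\geq\lambda\eps/2\). By \eqref{eq:hyper} and interpolation between \(L^1\) and
\(L^2\), we have \(\|T_\rho f\|_2\leq\|f\|_1^\gamma\|f\|_2^{1-\gamma}\). H\"older's
inequality then gives
\begin{equation}
\label{eq:every-order}
\sum_{i=1}^n\|T_\rho\xi_i^A\|_2\,\|T_\rho\xi_i^B\|_2
\,\leq\,\bigl(2\sqrt{\Delta_*}\bigr)^\gamma
\,\leq\,2\,\Delta_*^{\lambda\eps/4}\,.
\end{equation}

We now order the coordinates according to independent labels
\(\tau_1,\dots,\tau_n\), uniform on \([0,1]\). Let \(I_i=\{j:\tau_j<\tau_i\}\). The
increment \(\xi_i^A\) produced by revealing the coordinate \(i\) is the sum of the
components \((\1_A)_S\) with \(i\in S\subseteq I_i\cup\{i\}\), whence
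\[
\|T_\rho\xi_i^A\|_2\,=\,
\Bigl(\sum_{S\ni i}\rho^{2|S|}\,w_A(S)\,
\1_{\{S\setminus\{i\}\subseteq I_i\}}\Bigr)^{1/2}\,.
\]
Conditionally on \(\tau_i=t\), the set \(I_i\) contains each other coordinate
independently with probability \(t\). The expectation of the Euclidean norm of a
random vector is at least the norm of its expectation. So, for \(t\geq\rho\),
\[
\E\bigl[\|T_\rho\xi_i^A\|_2\mid\tau_i=t\bigr]
\,\geq\,\Bigl(\sum_{S\ni i}\rho^{2|S|}\,t^{2|S|-2}\,w_A(S)\Bigr)^{1/2}
\,\geq\,\sqrt{\alpha_i}\,,
\]
and the same holds for \(B\). Both norms are non-decreasing functions of \(I_i\). By
the Harris inequality \cite{Harris}, the conditional expectation of their product is
at least \(\sqrt{\alpha_i\beta_i}\) when \(t\geq\rho\). Averaging
\eqref{eq:every-order} over the labels and using \(1-\rho\geq\eps/4\), we obtain
\eqref{eq:affinity}.

Let \(K=\{i:\alpha_i\geq\beta_i\}\). Let \(h\) be the conditional expectation of
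\(\1_A\) given the coordinates in \(K\), and set \(A'=\{h>1/2\}\). Then
\[
\mu(A\triangle A')\,=\,\E[\min(h,1-h)]\,\leq\,2\,\E[h(1-h)]
\,=\,2\sum_{S\not\subseteq K}w_A(S)
\,\leq\,\NS_\eps(A)+2\sum_{i\notin K}\alpha_i\,,
\]
where we used the identity
\(\NS_\eps(A)=2\sum_S\bigl(1-(1-\eps)^{|S|}\bigr)w_A(S)\). The same construction with
the complement of \(K\) gives an event \(B'\) such that
\(\mu(B\triangle B')\leq\NS_\eps(B)+2\sum_{i\in K}\beta_i\). Finally,
\[
\sum_{i\notin K}\alpha_i+\sum_{i\in K}\beta_i
\,=\,\sum_{i=1}^n\min(\alpha_i,\beta_i)
\,\leq\,\sum_{i=1}^n\sqrt{\alpha_i\beta_i}\,,
\]
and \eqref{eq:affinity} completes the proof.
\end{proof}

\noindent
When \(A=B\), the left-hand side of \eqref{eq:affinity} is at least the covariance of
\(\1_A(x)\) and \(\1_A(x^\eps)\). For a fixed bias, any sequence of events such that
\(\Delta(A_n,A_n)\) or \(D(A_n,A_n)\) tends to zero is therefore noise sensitive in
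the sense of \cite{BKS}.

\section{Examples and sharpness}
\label{sec:examples}

The following examples show in which respects the four theorems cannot be improved,
and what they leave out. Bits are uniform unless a bias is mentioned.

\paragraph{The class of couplings.}
Let \(A_1,\dots,A_k\) be increasing events under \(\mu_p\), with \(p\leq1/k\). We can
couple the configurations, independently over the coordinates, so that no coordinate
is open in two of them. Under this coupling, the disjoint testimony and the product of
the events coincide almost surely. The supremum over \(P\) and the infimum over \(Q\)
in theorem~\ref{thm:coupling} are thus equal in this case. On the other hand, the
theorem fails for arbitrary couplings. If \(A=\{x_1=1\}\) and \(B=\{x_2=1\}\), then
\(\mu(A\circ B)=1/4\), but \(A\times B\) has probability zero under any coupling in
which \(y_2=1-x_1\).

\paragraph{The AND event.}
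Under \(\mu_p\), let \(A=B\) be the event that all the coordinates are open. The
disjoint testimony is empty, hence \(\Delta=\Delta_*=p^{2n}\). The spectral sample
contains each coordinate independently with probability \(q\), so that
\[
\Gamma(A,A)\,=\,p^{2n}\bigl(1-(1-q^2)^n\bigr)\,.
\]
Letting \(n\) go to infinity shows that the constant of theorem~\ref{thm:spectral} is
optimal for every \(p\). Moreover \(\J=nq^2p^{2n}\), and \(\log(eR/\J)\) is equivalent
to \(n\log(1/p)\). Theorem~\ref{thm:influence} therefore has the right order as well,
and its logarithm cannot be replaced by anything of smaller order.

\paragraph{Majority and parities.}
Let \(n\) be odd and let \(A=B\) be the majority event, for which \(\Delta=1/4\).
Every influence is equivalent to \(\sqrt{2/(\pi n)}\). Hence \(\J\) converges to
\(1/(8\pi)\), and theorem~\ref{thm:influence} gives the right order. By symmetry, we
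have for every \(\ell\)
\[
\Gamma(A,A)\,\leq\,\frac{\ell^2}n+2\sum_{|S|>\ell}w_A(S)\,.
\]
Majority being noise stable \cite{BKS}, the last sum tends to zero as \(\ell\) goes to
infinity, uniformly in \(n\). Thus \(\Gamma(A,A)\) tends to zero.

For the opposite behavior, take an \(r\times r\) array of bits and two more
coordinates \(a\) and \(b\), uniform on \(\{1,\dots,r\}\). Let \(A\) be the event that
row \(a\) has an even sum, and \(B\) the event that column \(b\) has an even sum.
Every witness for \(A\) contains a row, and so does every non-empty \(S\) with
\(w_A(S)>0\). The same is true for \(B\) with columns. Hence \(\Delta=1/4\) and
\(\Gamma=1/16\). In any ordering, an entry \(i\) of the array has \(J_i(A)=1/(4r)\) if
it is the last of its row, and \(J_i(A)=0\) otherwise, and likewise for \(B\). The
coordinates \(a\) and \(b\) each affect only one event. So \(\J\leq1/(16r)\).

Parities also explain why we do not use the usual influences. Let \(A=B\) be the event
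that the first \(\ell\) bits are open and that the others have an even sum. Then
\(\Delta\leq4^{-\ell}\), whereas \(\sum_i\Inf_i(A)^2\geq(n-\ell)4^{-\ell}\) is
unbounded in \(n\).

\paragraph{Crossed tribes.}
This example shows that noise stability is needed in theorem~\ref{thm:stability}, even
for increasing events. Take \(\ell=\lfloor2^r/r\rfloor\) disjoint \(r\times r\) arrays
of bits. Let \(A\) be the event that some row of some array is open, and \(B\) the
event that some column of some array is open. Their probabilities converge to
\(1-1/e\) as \(r\) grows. On \((A\cap B)\setminus(A\circ B)\), an open row meets an
open column. By the Harris inequality and a union bound,
\[
\Delta(A,B)\,\leq\,\mu(A\cap B)-\mu(A\circ B)
\,\leq\,\ell r^2\,2^{1-2r}\,\leq\,r\,2^{1-r}\,.
\]
Suppose that \(A'\) depends on a set \(K\) of coordinates and \(B'\) on its
complement. No array has both a row inside \(K\) and a column outside \(K\). By
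symmetry, we may assume that at least half of the arrays have no row inside \(K\). Let
\(x'\) be obtained from \(x\) by resampling the coordinates outside \(K\). Any row is
open in \(x\) or in \(x'\) with probability at least \(2^{-r}\), and this improves to
\(\frac32\,2^{-r}\) if the row is not inside \(K\). Since
\(\1_{A'}(x)=\1_{A'}(x')\), we get
\[
\mu(A\triangle A')\,\geq\,\frac12\,\P\bigl(\1_A(x)\neq\1_A(x')\bigr)
\,=\,\mu(A^c)-\P(x\notin A,\ x'\notin A)
\,\geq\,e^{-1}-e^{-5/4}-o(1)\,,
\]
which exceeds \(0.08\) for large \(r\). The gap tends to zero, yet the pair stays far
from all the cases of equality.

Here \(\NS_\eps(A)\) and \(\NS_\eps(B)\) are at most \(r\eps\). Taking
\(\eps=1/(100r)\), we see that a gap as small as \(e^{-c/\eps}\), for some \(c>0\),
does not make the last term of theorem~\ref{thm:stability} dispensable. The theorem
makes this term small as soon as \(\log(1/\Delta)\) is large compared with
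\(\eps^{-1}\log(1/\eps)\). This condition is thus optimal up to the logarithmic
factor.

\paragraph{What the bounds do not see.}
Our results are lower bounds, and they do not determine the gap in general. Those of
theorems~\ref{thm:spectral} and~\ref{thm:influence} are small whenever one of the
events has probability close to one. They miss the thresholds exhibited in
\cite{Tesio}, whose probability and gap both tend to one. No lower bound which is
stable under small modifications of the events can detect this example, because these
thresholds are close to the whole space. Another question remains open. By
theorem~\ref{thm:stability}, two noise stable events with a small gap \(\Delta\) are
almost independent. We do not know whether this holds for all events.

\begin{thebibliography}{99}

\bibitem{AKS}
A.~Ambainis, J.~Kempe and O.~Sattath, \emph{A quantum Lov\'asz local lemma},
J. ACM \textbf{59} (2012), article 24.

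\bibitem{BKS}
I.~Benjamini, G.~Kalai and O.~Schramm, \emph{Noise sensitivity of Boolean functions
and applications to percolation}, Publ. Math. IH\'ES \textbf{90} (1999), 5--43.

\bibitem{BJ}
J.~van den Berg and J.~Jonasson, \emph{A BK inequality for randomly drawn subsets of
fixed size}, Probab. Theory Related Fields \textbf{154} (2012), 835--844.

\bibitem{BK}
J.~van den Berg and H.~Kesten, \emph{Inequalities with applications to percolation and
reliability}, J. Appl. Probab. \textbf{22} (1985), 556--569.

\bibitem{BDST}
G.~Blanc, J.~Docter, C.~Strassle and L.-Y.~Tan, \emph{Proof of the Aaronson--Ambainis
conjecture: an exposition}, arXiv:2611.11626 (2026).

\bibitem{Borell}
C.~Borell, \emph{Positivity improving operators and hypercontractivity},
Math. Z. \textbf{180} (1982), 225--234.

\bibitem{CerfTesio}
R.~Cerf and P.~Tesio, \emph{The case of equality in BK}, arXiv:2607.02272 (2026).

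\bibitem{CLL}
F.~Chang, H.~Liu and M.~Liu, \emph{A proof of Chv\'atal's conjecture via a sharp
correlation inequality}, arXiv:2609.19123 (2026).

\bibitem{DSC}
P.~Diaconis and L.~Saloff-Coste, \emph{Logarithmic Sobolev inequalities for finite
Markov chains}, Ann. Appl. Probab. \textbf{6} (1996), 695--750.

\bibitem{DS}
D.~L.~Donoho and P.~B.~Stark, \emph{Uncertainty principles and signal recovery},
SIAM J. Appl. Math. \textbf{49} (1989), 906--931.

\bibitem{Gilardoni}
G.~L.~Gilardoni, \emph{On Pinsker's and Vajda's type inequalities for Csisz\'ar's
\(f\)-divergences}, IEEE Trans. Inform. Theory \textbf{56} (2010), 5377--5386.

\bibitem{Gladkov}
N.~Gladkov, \emph{Percolation inequalities and decision trees},
arXiv:2408.08457 (2024).

\bibitem{GR}
L.~Goldstein and Y.~Rinott, \emph{Functional BKR inequalities, and their duals, with
applications}, J. Theoret. Probab. \textbf{20} (2007), 275--293.

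\bibitem{Harris}
T.~E.~Harris, \emph{A lower bound for the critical probability in a certain
percolation process}, Proc. Cambridge Philos. Soc. \textbf{56} (1960), 13--20.

\bibitem{KSS}
J.~Kahn, M.~Saks and C.~Smyth, \emph{The dual BKR inequality and Rudich's conjecture},
Combin. Probab. Comput. \textbf{20} (2011), 257--266.

\bibitem{KMS}
N.~Keller, E.~Mossel and A.~Sen, \emph{Geometric influences II: correlation
inequalities and noise sensitivity}, Ann. Inst. Henri Poincar\'e Probab. Stat.
\textbf{50} (2014), 1121--1139.

\bibitem{LMSS}
C.~R.~Laumann, R.~Moessner, A.~Scardicchio and S.~L.~Sondhi, \emph{Random quantum
satisfiability}, Quantum Inf. Comput. \textbf{10} (2010), 1--15.

\bibitem{MOS}
E.~Mossel, K.~Oleszkiewicz and A.~Sen, \emph{On reverse hypercontractivity},
Geom. Funct. Anal. \textbf{23} (2013), 1062--1097.

\bibitem{ODonnell}
R.~O'Donnell, \emph{Analysis of Boolean functions}, Cambridge University Press, 2014.

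\bibitem{RT}
R.~R.~Radhakrishnan and V.~Tassion, \emph{Strict inequalities for arm exponents in
planar percolation}, arXiv:2410.23250 (2024).

\bibitem{Reimer}
D.~Reimer, \emph{Proof of the van den Berg--Kesten conjecture},
Combin. Probab. Comput. \textbf{9} (2000), 27--32.

\bibitem{Talagrand}
M.~Talagrand, \emph{How much are increasing sets positively correlated?},
Combinatorica \textbf{16} (1996), 243--258.

\bibitem{Tesio}
P.~Tesio, \emph{How much do increasing events occur disjointly?},
arXiv:2610.32658 (2026).

\bibitem{Voiculescu}
D.~Voiculescu, \emph{Limit laws for random matrices and free products},
Invent. Math. \textbf{104} (1991), 201--220.

\end{thebibliography}

\end{document}
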